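\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\fA}{\mathfrak A}
\newcommand{\caD}{\mathcal D}
\newcommand{\caE}{\mathcal E}
\newcommand{\caG}{\mathcal G}
\newcommand{\caK}{\mathcal K}
\newcommand{\caL}{\mathcal L}
\newcommand{\caP}{\mathcal P}
\newcommand{\caR}{\mathcal R}
\newcommand{\caT}{\mathcal T}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

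\begin{document}

\title{Derivation of Mott's variable range hopping law from the Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Mott's law for the low temperature dc conductivity, starting from a Hamiltonian: a Fermi gas in a strong random potential on $\Z^d$, $d\ge2$, weakly coupled to local phonon baths. To leading order in the coupling, the conductivity exists and is bounded above and below by functions of the form $\exp(-\mathrm{const}\cdot T^{-1/(d+1)})$.

Earlier proofs concern a random walk or a resistor network with postulated sites and rates. Here the hopping process is derived, it retains the Pauli exclusion, and its rates are given by the true eigenfunctions. The upper bound comes from the local gap structure of De Roeck, Elgart and Fraas: the states in a thin energy window occupy small, separate patches. The lower bound comes from the breakdown of this structure when the window is widened by a constant factor.

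The derivation also requires, and we prove, that the eigenvalues of the localized Anderson model are almost surely rationally independent.
\end{abstract}

\maketitle

\section{Introduction}

We study electrons that move in a random potential and exchange energy with lattice vibrations. The formal Hamiltonian is
\begin{equation}\label{eq:H}
H_\lambda=\sum_{x,y}h(x,y)\,a_x^*a_y+H_{ph}+\lambda\sum_x n_xq_x,\qquad n_x=a_x^*a_x .
\end{equation}
The $a_x$, $x\in\Z^d$, are annihilation operators of spinless fermions, and $h=\Delta+V_\omega$ is the Anderson Hamiltonian,
\[
(h\psi)(x)=\sum_{y\sim x}\psi(y)+\omega_x\psi(x),
\]
with i.i.d.\ random variables $\omega_x$. The operator $q_x$ is the field of a free phonon bath attached to the site $x$ and prepared at inverse temperature $\beta=1/T$.

At strong disorder all eigenstates of $h$ are localized, and for $\lambda=0$ no direct current flows. We determine the temperature dependence of the current that the phonons make possible.

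\subsection{Variable range hopping}

Mott \cite{Mott} predicted that the conductivity of an Anderson insulator in dimension $d\ge2$ behaves at low temperature as
\begin{equation}\label{eq:Mott}
\sigma\sim\exp\big(-(T_0/T)^{1/(d+1)}\big).
\end{equation}
This law is observed in amorphous and doped semiconductors, and it is a standard experimental signature of localization. Mott's argument is short. The states whose energies lie within $\delta$ of the Fermi energy $E_F$ are a distance $\ell\sim\delta^{-1/d}$ apart. A hop between two of them costs a tunneling factor $e^{-c\ell}$ and a Boltzmann factor $e^{-\beta\delta}$. The product is largest for $\ell\sim\beta^{1/(d+1)}$, which gives \eqref{eq:Mott}. The hopping rates are due to Miller and Abrahams \cite{MA}, and the formulation as a percolation problem to Ambegaokar, Halperin and Langer \cite{AHL}.

To turn this argument into a theorem about \eqref{eq:H}, one has to answer three questions.
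\begin{enumerate}
\item Why does the quantum evolution of an infinite system, whose Bohr frequencies are dense, reduce to jumps between eigenstates?
\item Do the eigenstates have the geometry that the argument assumes? In particular, are their overlaps bounded from \emph{below}?
\item Does the conclusion survive the correlations created by the Pauli principle?
\end{enumerate}

\subsection{The measured conductivity}

The phonons absorb energy but not charge, so the conductivity can be read off from the relaxation of a density profile. Fix a real, non-zero $\varphi\in C_c^\infty(\R^d)$, and for $L\in\mathbb N$ set
\[
\varphi_L(x)=\varphi(x/L),\qquad N_L=\sum_x\varphi_L(x)\,n_x .
\]
Initially the electrons are in equilibrium in the additional potential $-v\varphi_L$. That is, their state $\varrho^v$ is the gauge invariant quasi-free state with one-particle density matrix
\[
\big(1+e^{\beta(h-v\varphi_L-E_F)}\big)^{-1}.
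\]
At time $0$ this potential is removed, and baths are attached to the sites of a finite set $\Lambda$. The electrons always occupy the whole lattice, and the cutoff $\Lambda$ will be removed. Let $\varrho_t$ be the state of the electrons at time $t$, defined in Section \ref{sec:dyn}, and let
\[
\mathbf J(t)=-\frac{d}{dt}\varrho_t(N_L).
\]
By the continuity equation, $\mathbf J$ is the sum over all bonds of the expected current times the drop of $\varphi_L$ along the bond. The electrochemical potential is $E_F+v\varphi_L$. After an initial transient, and before the profile has flattened, Ohm's law therefore predicts $\mathbf J\approx\sigma vL^{d-2}\|\nabla\varphi\|_2^2$.

Hops occur on the time scale $\lambda^{-2}$. We average over a window of length $s^{-1}\lambda^{-2}$ and define the measured conductivity by
\begin{equation}\label{eq:sigmam}
\sigma_m=\frac1{vL^{d-2}\|\nabla\varphi\|_2^2}\int_0^\infty w_s(\tau)\,\mathbf J(\tau/\lambda^2)\,d\tau,\qquad w_s(\tau)=2s\,(e^{-s\tau}-e^{-2s\tau}).
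\end{equation}
The probability density $w_s$ vanishes at $\tau=0$. This removes the initial depolarization pulse, which is present even without phonons.

\subsection{Microscopic derivation of Mott's law}

Our main result is the following.

\begin{thm}\label{thm:main}
Let $d\ge2$, let Assumptions \ref{as:dis}--\ref{as:bath} below hold, and let $E_F$ be an interior point of the almost sure spectrum of $h$. For every $\beta\ge1$ the iterated limit
\begin{equation}\label{eq:sigma}
\sigma(\beta)=\lim_{s\downarrow0}\ \lim_{L\to\infty}\ \E\ \lim_{v\to0}\ \lim_{\substack{\lambda\downarrow0\\ \Lambda\uparrow\Z^d}}\lambda^{-2}\sigma_m
\end{equation}
exists, the two inner limits almost surely, and it does not depend on $\varphi$. There are constants $c,C,\beta_0\in(0,\infty)$ such that
\[
e^{-C\beta^{1/(d+1)}}\le\sigma(\beta)\le e^{-c\beta^{1/(d+1)}}\qquad\text{for all }\beta\ge\beta_0 .
\]
\end{thm}

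\begin{rem}\leavevmode
\begin{enumerate}
\item The assumptions hold, for example, if $\omega_x$ is uniformly distributed on a sufficiently long interval and the baths have an ohmic spectral density with a Gaussian cutoff.
\item No relation between $\lambda$ and $\Lambda$ is imposed in the innermost limit.
\item As in the theory of Miller and Abrahams, $\sigma(\beta)$ is the coefficient of $\lambda^2$. We make no claim about a fixed $\lambda>0$.
\item We determine the exponent in \eqref{eq:Mott}, but not the constant $T_0$.
\end{enumerate}
\end{rem}

The earlier mathematical work is of two kinds. The first starts from an effective model. The eigenstates are replaced by a point process with independent energy marks, the overlaps by an exponential function of the distance, and the Fermi gas by one random walker or by a resistor network. In this setting, lower and upper bounds of the form \eqref{eq:Mott} were proved by Faggionato, Schulz-Baldes and Spehner \cite{FSS} and by Faggionato and Mathieu \cite{FM}. For Poisson points, under conditions on the marks, Faggionato \cite{F} also identified $T_0$. These are the results closest to ours. Questions (i)--(iii) lie outside their scope; as explained in \cite{F}, the underlying exclusion process is disordered, non-gradient and of infinite range. Nearest neighbor exclusion with site disorder at a fixed temperature is treated in \cite{FMa,Q}.

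The second kind concerns the reduction to a Markov process. Davies \cite{Da} proved it for a confined system. Kinetic models for localized electrons were postulated and studied in \cite{ABS}, and master equations for many-body systems are derived in \cite{NR,SNMU,SA}. These works do not address \eqref{eq:Mott}. To our knowledge, Theorem \ref{thm:main} is the first proof of Mott's law from a Hamiltonian, and also the first for a hopping process with exclusion. Mott's formula for the ac conductivity at $T=0$, see \cite{KLM}, is a different statement that involves no phonons.

Our starting point is an idea from the derivation of Kubo's formula by De Roeck, Elgart and Fraas \cite{DEF}. They observed that the boxes of size $\ell$ which carry spectrum in a thin window around $E_F$ do not percolate. The system then behaves as a gapped one, apart from small patches that carry no current across the sample. They call this a \emph{local gap structure}. We establish a version of it in infinite volume, for windows of width $c\ell^{-d}$ (Theorem \ref{thm:patch}). Charge can leave a patch only by tunneling over the distance $\ell$ or by activation across the window, and this gives the upper bound. For the lower bound we show that the structure is sharp: on a length scale larger by a constant factor, the states in the window form a percolating network (Theorem \ref{thm:bridge}). Mott's length $\beta^{1/(d+1)}$ is the scale at which the two costs are equal. The passage from percolation to conductivity, by test functions that are constant on clusters and by disjoint crossings, follows the strategy of \cite{AHL,FM,F}.

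The paper proceeds as follows. Section \ref{sec:kin} contains the assumptions and the kinetic limit, Theorem \ref{thm:kin}, which answers Question (i). The two results that answer Question (ii) are stated in Section \ref{sec:gap} and proved in Section \ref{sec:loc}. The kinetic limit is proved in Section \ref{sec:weak}. Section \ref{sec:Mott} deals with Question (iii) and proves Theorem \ref{thm:main}. Appendix \ref{app:ind} establishes the rational independence of the eigenvalues, which may be of independent interest. Two auxiliary lemmas are in Appendix \ref{app:aux}.

\section{Kinetic limit}\label{sec:kin}

We write $|x|$ for the maximum norm and $\Lambda_R(x)=\{y\in\Z^d:|y-x|\le R\}$. The letters $c$ and $C$ denote positive constants that may change from line to line. They may depend on the model, on $E_F$ and on $\varphi$. Outside Section \ref{sec:weak} they do not depend on $\beta\ge1$, and they never depend on $\ell$, $L$ or $s$.

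\subsection{Localized electrons}

For $\Theta\subset\Z^d$, let $h^\Theta$ be the restriction of $h$ to $\ell^2(\Theta)$, let $G^\Theta(x,y;z)$ be its Green function, and let $P_I^\Theta=\chi_I(h^\Theta)$. The eigenfunction correlator is
\[
Q^\Theta(x,y;I)=\sup\big\{|f(h^\Theta)(x,y)|:\ f\text{ Borel},\ |f|\le\chi_I\big\}.
\]
We omit $\Theta$ when $\Theta=\Z^d$, and $I$ when $I=\R$.

\begin{assumption}[Disorder]\label{as:dis}
The $\omega_x$ are i.i.d., with a density $\rho$ that is supported in $[-\omega_*,\omega_*]$ and is bounded above and away from zero on this interval.
\end{assumption}

The spectrum of $h$ is then almost surely $[-2d-\omega_*,2d+\omega_*]$.

\begin{assumption}[Complete localization]\label{as:loc}
There are $C,c_*>0$ such that $\E\,Q^\Theta(x,y)\le Ce^{-c_*|x-y|}$ for all $x,y\in\Theta$, whenever $\Theta$ is a cube or $\Z^d$.
\end{assumption}

This holds at large disorder \cite{AM,AW}, and it implies that $h$ almost surely has pure point spectrum. By a theorem of Simon \cite{Si}, every $\delta_x$ is then almost surely a cyclic vector. Thus the eigenvalues $E_j$, $j\in\mathbb N$, are simple, and the real normalized eigenfunctions $\psi_j$ vanish nowhere. They can be enumerated measurably \cite{GK}. We have
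\[
Q(x,y;I)=\sum_{E_j\in I}|\psi_j(x)\psi_j(y)| .
\]
Since $\sum_yQ(0,y)<\infty$ almost surely, every $\psi_j$ belongs to $\ell^1(\Z^d)$. We will use two symmetric stochastic matrices,
\[
W_{jk}=\sum_x\psi_j(x)^2\psi_k(x)^2,\qquad M(x,y)=\sum_j\psi_j(x)^2\psi_j(y)^2 .
\]
From $M\le Q^2\le Q$ we get
\begin{equation}\label{eq:M}
\E\,M(x,y)\le Ce^{-c_*|x-y|}.
\end{equation}

Let $\fA$ be the $C^*$-algebra generated by the operators $a(f)=\sum_x\overline{f(x)}a_x$, $f\in\ell^2(\Z^d)$. The free evolution $A\mapsto A(t)$ is the automorphism group with $a(f)(t)=a(e^{ith}f)$. Set $\hat a_j=a(\psi_j)$ and $\eta_j=\hat a_j^*\hat a_j$. The occupation numbers $\eta_j$ generate a commutative algebra, which we identify with $C(X)$, $X=\{0,1\}^{\mathbb N}$.

By a \emph{monomial} we mean a product, over a finite set of indices $j$, of one factor from $\{\hat a_j,\hat a_j^*,\eta_j\}$ for each $j$. Monomials span a dense subspace of $\fA$. Each satisfies $A(t)=e^{i\xi t}A$, where the frequency $\xi$ is an integer combination of eigenvalues. By Theorem \ref{thm:ind}, almost surely $\xi=0$ only for monomials in $C(X)$. Consequently, for every $A\in\fA$,
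\begin{equation}\label{eq:mean}
\bar A:=\lim_{t\to\infty}\frac1t\int_0^tA(u)\,du\quad\text{exists in norm and lies in }C(X).
\end{equation}
For instance, $\bar n_x=\sum_j\psi_j(x)^2\eta_j$.

\subsection{Phonons and the coupled dynamics}\label{sec:dyn}

A bath is specified by its spectral density $J$. We set
\[
J_\beta(\xi)=\frac{J(\xi)}{1-e^{-\beta\xi}},\qquad \Gamma(t)=\int_\R J_\beta(\xi)e^{-i\xi t}d\xi .
\]

\begin{assumption}[Baths]\label{as:bath}
The function $J$ is continuous, odd, and positive on $(0,\infty)$. For some $p\ge1$ it satisfies $c\xi^p\le J(\xi)\le C\xi$ on $(0,1]$. For each $\beta\ge1$, both $J_\beta$ and $\Gamma$ are integrable.
\end{assumption}

An example is $J(\xi)=\xi^pe^{-\xi^2}$ with $p$ an odd integer.

We use the Araki--Woods representation of the thermal baths, in the form given in \cite{JP}. The Hilbert space is the bosonic Fock space over $L^2(\R)\otimes\ell^2(\Lambda)$, and the thermal state is its vacuum $\Omega$. Let $b_x(t)$ be the annihilation operator of the function $e^{i\xi t}J_\beta(\xi)^{1/2}\otimes\delta_x$. The freely evolved field is $q_x(t)=b_x(t)+b_x(t)^*$, and
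\begin{equation}\label{eq:ccr}
[b_x(t),q_y(u)]=\delta_{xy}\Gamma(t-u),\qquad b_x(t)\Omega=0 .
\end{equation}

Given a state $\varrho$ on $\fA$, we let $\fA$ act in the GNS representation of $\varrho$, with cyclic vector $\Omega_\varrho$. The evolution generated by \eqref{eq:H} reads, in the interaction picture,
\[
i\partial_tU(t,u)=\lambda\sum_{x\in\Lambda}n_x(t)q_x(t)\,U(t,u),\qquad U(u,u)=1 .
\]
A product of $n$ fields has norm at most $C^n((k+n)!/k!)^{1/2}$ on $k$-phonon vectors. Hence the Dyson series converges on the vectors for which the phonon number has all exponential moments, preserves this subspace, and defines a unitary propagator. All vectors that we differentiate lie in this subspace. We set
\[
\Psi_t=U(t,0)\,\Omega_\varrho\otimes\Omega,\qquad\varrho_t(A)=\langle\Psi_t,A(t)\Psi_t\rangle,\quad A\in\fA .
\]

\subsection{The hopping process}

Let $\eta^{jk}$ be the configuration $\eta$ with the coordinates $j$ and $k$ exchanged. The Miller--Abrahams exclusion process has the generator
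\begin{equation}\label{eq:gen}
\caL F(\eta)=\sum_{j\ne k}r_{jk}\,\eta_j(1-\eta_k)\big(F(\eta^{jk})-F(\eta)\big),\qquad r_{jk}=2\pi J_\beta(E_j-E_k)W_{jk}.
\end{equation}
Since $J_\beta(\xi)\le J(|\xi|)(1+1/|\xi|)$, we have $r_{jk}\le CW_{jk}$. So the rates into and out of a state are summable, uniformly in the state.

Let $\osc_jF$ be the largest change of $F$ under a change of the coordinate $j$, and let $\caD=\{F\in C(X):\sum_j\osc_jF<\infty\}$. By \cite[Theorem I.3.9]{Li}, the closure of $\caL|_\caD$ generates a Markov semigroup $e^{\tau\caL}$ on $C(X)$. It preserves $\caD$, and
\begin{equation}\label{eq:Lig}
\osc_j(e^{\tau\caL}F)\le\sum_k(e^{C\tau W})_{jk}\osc_kF,\qquad F\in\caD .
\end{equation}
Setting $\eta_j=0$ for $j>n$ in $F$ does not increase its oscillations. By dominated convergence, the cylinder functions therefore form a core as well.

Let $\nu$ be the product measure with $\nu(\eta_j)=p_j:=(1+e^{\beta(E_j-E_F)})^{-1}$. For functions on $X$, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_\nu$ refer to $L^2(\nu)$. The identity $J_\beta(-\xi)=e^{-\beta\xi}J_\beta(\xi)$ shows that $\kappa_{jk}:=r_{jk}p_j(1-p_k)$ is symmetric. Hence $\nu$ is reversible, and $\caL$ extends to a self-adjoint operator on $L^2(\nu)$ with core $\caD$. For real $F\in\caD$ its Dirichlet form is
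\begin{equation}\label{eq:Dir}
\caE(F)=-\langle F,\caL F\rangle=\frac12\sum_{j\ne k}\kappa_{jk}\|D_{jk}F\|_\nu^2,\qquad D_{jk}F=F|_{\eta_j=0,\eta_k=1}-F|_{\eta_j=1,\eta_k=0}.
\end{equation}

\begin{thm}[Kinetic limit]\label{thm:kin}
Let Assumptions \ref{as:dis}--\ref{as:bath} hold. For almost every $\omega$ and every initial state $\varrho$, the following holds as $\lambda\downarrow0$ and $\Lambda\uparrow\Z^d$ in an arbitrary way.
\begin{enumerate}
\item For $F\in C(X)$, $\varrho_{\tau/\lambda^2}(F)\to\varrho(e^{\tau\caL}F)$, locally uniformly in $\tau\ge0$.
\item For $A\in\fA$ and $w\in L^1(0,\infty)$,
\[
\int_0^\infty w(\tau)\varrho_{\tau/\lambda^2}(A)\,d\tau\to\int_0^\infty w(\tau)\varrho(e^{\tau\caL}\bar A)\,d\tau .
\]
\end{enumerate}
\end{thm}

The proof is in Section \ref{sec:weak}.

\section{Local gap structure and its breakdown}\label{sec:gap}

The results of this section concern $h$ alone and use Assumptions \ref{as:dis}--\ref{as:loc}. The first is the form of the local gap structure of \cite{DEF} that we need. In that work the volume is finite, the window has width $\ell^{-d/q}$ with $q<1$, and each patch comes with a spectral gap of its own. We do not need those gaps, but Mott's exponent requires the width $\ell^{-d}$.

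\begin{thm}[Local gap structure]\label{thm:patch}
There is $c_0>0$ such that for every $\ell\in\mathbb N$ one can find a random family of disjoint sets $\caT_\gamma\subset\Z^d$, called patches, with the following properties.
\begin{enumerate}
\item (Size of patches) Let $D(x)$ be the diameter of the patch containing $x$, and $D(x)=0$ if there is none. Then $\PP(D(x)\ge r\ell)\le e^{-r}$ for all $r>0$.
\item (Support of eigenfunctions) If $|E_j-E_F|\le c_0\ell^{-d}$ and $\sum_{z\in\Lambda_\ell(x)}\psi_j(z)^2\ge\frac12$, then $\Lambda_\ell(x)$ lies in a single patch.
\end{enumerate}
\end{thm}

The second result says that, on the scale $\alpha\ell$ with $\alpha$ large, the states in such a window connect prescribed sites.

\begin{thm}[Bridges]\label{thm:bridge}
There are $c,C>0$ and $C_0\in\mathbb N$ such that the following holds for every integer $\alpha\ge2$ and all integers $\ell\ge\ell_0(\alpha)$. Let $R=\alpha\ell$, let $|x-y|\le R$, and let $I\subset[E_F-2\ell^{-d},E_F+2\ell^{-d}]$ be an interval of length $\ell^{-d}$. Then there is an event $\caG(x,y,I)$ such that
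\begin{enumerate}
\item $\caG(x,y,I)$ is determined by the potential in $\Lambda_{C_0\alpha R}(x)$;
\item $\PP(\caG(x,y,I))\ge1-Ce^{-c\alpha}$;
\item $Q(x,y;I)\ge e^{-5\alpha R}$ on $\caG(x,y,I)$.
\end{enumerate}
\end{thm}

An individual eigenfunction is sensitive to the potential far away, since it can hybridize with a distant state; see \cite[Appendix A]{DEF}. The correlator $Q$ sums over all states that share the weight of a local one. This is why the event in Theorem \ref{thm:bridge} can be strictly local, although (iii) concerns the infinite volume operator.

\section{Eigenfunctions in a thin window}\label{sec:loc}

\subsection{Consequences of Assumptions \ref{as:dis}--\ref{as:loc}}

We use the following known facts. For finite $\Theta$ and real $E$, one has the a priori bound \cite{AM,AW}
\begin{equation}\label{eq:apriori}
\E|G^\Theta(x,y;E)|^{1/2}\le C .
\end{equation}
For a Borel function $f\ge0$ that does not depend on $\omega_z$, spectral averaging \cite{SW} gives
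\begin{equation}\label{eq:avg}
\int_\R f(h^\Theta)(z,z)\,d\omega_z=\int_\R f(E)\,dE .
\end{equation}
If $\Theta$ is a cube or $\Z^d$, $S\subset\Theta$ is finite and $\operatorname{Im}z>0$, then \cite{GV,BHS}
\begin{equation}\label{eq:GV}
\E\det\big(\operatorname{Im}G^\Theta(x,y;z)\big)_{x,y\in S}\le(\pi\|\rho\|_\infty)^{|S|}.
\end{equation}
For a cube $B$ and an interval $I$, Minami's estimate \cite{Mi} states that $\PP(\tr P^B_I\ge2)\le C|I|^2|B|^2$. Covering the spectrum by overlapping intervals of length $2\epsilon$, with $\epsilon\le1$, gives
\begin{equation}\label{eq:Min}
\PP\big(h^B\text{ has two eigenvalues, counted with multiplicity, at distance}\le\epsilon\big)\le C\epsilon|B|^2 .
\end{equation}
Finally, the density of states is bounded below on compact subsets of the interior of the spectrum \cite{HM}. So for all intervals $I$ in a fixed neighborhood of $E_F$,
\begin{equation}\label{eq:HM}
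\E\,P_I(0,0)\ge c|I| .
\end{equation}

We draw three consequences.

\begin{lemma}\label{lem:exp}
Let $\Theta$ be a cube or $\Z^d$, let $S\subset\Theta$ be finite, and let $I$ be an interval. Set $\mathcal N=\sum_{x\in S}P_I^\Theta(x,x)$. Then $\E(1+t)^{\mathcal N/2}\le e^{Ct|I||S|}$ for all $t>0$.
\end{lemma}

\begin{proof}
Write $I=[E-\delta,E+\delta]$ and $Y=\delta\,\chi_S\operatorname{Im}(h^\Theta-E-i\delta)^{-1}\chi_S$. Then $0\le Y\le1$ and $\tr Y\ge\mathcal N/2$. Since $(1+t)^y\le1+ty$ on $[0,1]$, we have $(1+t)^{\mathcal N/2}\le\det(1+tY)$. Expanding the determinant in principal minors and using \eqref{eq:GV}, we find $\E\det(1+tY)\le(1+t\delta\pi\|\rho\|_\infty)^{|S|}$.
\end{proof}

Fix a smooth function $f_0$ with $\chi_{[-1/2,1/2]}\le f_0\le\chi_{[-1,1]}$. We call $f_0((\cdot-E)/\epsilon)$ the \emph{bump of width $\epsilon$ at $E$}. For a cube $B$ with inner boundary $\partial B$, set $Q^B(x,\partial)=\sum_{y\in\partial B}Q^B(x,y)$.

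\begin{lemma}\label{lem:local}
Let $B$ be a cube, let $x\in B\subset\Theta$, and let $f$ be a bump of width $\epsilon$. Then
\[
\|(f(h^\Theta)-f(h^B))\delta_x\|\le C\epsilon^{-1}Q^B(x,\partial).
\]
\end{lemma}

\begin{proof}
For all $u$ we have $\|(h^\Theta-h^B)e^{iuh^B}\delta_x\|\le2d\,Q^B(x,\partial)$. Duhamel's formula gives $\|(e^{ith^\Theta}-e^{ith^B})\delta_x\|\le2d|t|Q^B(x,\partial)$. Integrate against the Fourier transform $\hat f$, and use $\int|t\hat f(t)|dt=C/\epsilon$.
\end{proof}

The next lemma limits the effect of destructive interference on the Green function.

\begin{lemma}\label{lem:green}
Let $B$ be a cube, $x,z\in B$, and $|E|\le2d+\omega_*$. For all integers $n\ge\max(1,|x-z|)$ and all $\alpha>0$,
\[
\PP\big(|G^B(x,z;E)|<e^{-\alpha n}|G^B(z,z;E)|\big)\le Ce^{-c\alpha}.
\]
\end{lemma}

\begin{proof}
Almost surely $E$ is not an eigenvalue of any $h^\Theta$ with $\Theta\subset B$. We omit $E$ from the notation. For $y\in\Theta\setminus\{x,z\}$, the Schur complement formula gives
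\begin{align}
G^\Theta(y,y)^{-1}&=\omega_y-E-\sum_{u,u'\sim y}G^{\Theta\setminus y}(u,u'),\label{eq:S1}\\
G^\Theta(x,z)&=G^{\Theta\setminus y}(x,z)+G^\Theta(y,y)\sum_{u,u'\sim y}G^{\Theta\setminus y}(x,u)G^{\Theta\setminus y}(u',z).\notag
\end{align}
Thus $G^\Theta(x,z)/G^\Theta(y,y)$ is an affine function of $\omega_y$ with slope $G^{\Theta\setminus y}(x,z)$. If the slope is non-zero, then
\begin{equation}\label{eq:remove}
G^\Theta(x,z)=G^{\Theta\setminus y}(x,z)\,(\omega_y-\zeta)\,G^\Theta(y,y),
\end{equation}
where $\zeta$ does not depend on $\omega_y$. We have $\E|\omega_y-\zeta|^{-1/2}\le C$ because $\rho$ is bounded, and $\E|G^\Theta(y,y)|^{-1/2}\le C$ by \eqref{eq:S1} and \eqref{eq:apriori}.

Let $\Pi\subset B$ be a shortest nearest neighbor path from $z$ to $x$. It has at most $dn+1$ sites. Remove from $B$, one at a time, the sites that are adjacent to $\Pi$ and not on it. There are at most $Cn$ of them. In the remaining set $\Pi$ is a connected component, and $h^\Pi$ is tridiagonal with off-diagonal entries $1$. By Cramer's rule,
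\[
|G^\Pi(x,z)|=|\det(h^\Pi-E)|^{-1}\ge e^{-Cn}.
\]
Now restore the sites, applying \eqref{eq:remove} at each step. By induction, the slopes are almost surely non-zero. We obtain
\[
\frac{|G^B(z,z)|}{|G^B(x,z)|}\le e^{Cn}\prod_{i=1}^{C_1n}Y_i,\qquad Y_i\ge0,\quad\E\,Y_i^{1/2}\le C,
\]
for a fixed integer $C_1$. Here one factor is $|G^B(z,z)|$, and we have padded the product with factors equal to $1$. By H\"older's inequality, $\E(\prod_iY_i)^{1/(2C_1n)}\le C$. Markov's inequality completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:patch}}

We follow the cluster construction of \cite[Section 4.2]{DEF}, with Lemma \ref{lem:exp} taking the place of independence.

Let $I=[E_F-c_0\ell^{-d},E_F+c_0\ell^{-d}]$ and $\theta=3^{-d}/2$. Partition $\Z^d$ into the cubes $B_u=\ell u+[0,\ell)^d$, $u\in\Z^d$, and let $u(x)$ be the index of the cube containing $x$. Call $u$ \emph{resonant} if $\sum_{x\in B_u}P_I(x,x)\ge\theta$. Let $\tilde B_u$ be the union of the $B_{u'}$ with $|u'-u|\le2$. The patches are the connected components of the union of the $\tilde B_u$ over all resonant $u$.

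The cube $\Lambda_\ell(x)$ is covered by the $3^d$ cubes $B_u$ with $|u-u(x)|\le1$. Under the hypothesis of (ii), one of these $u$ is resonant, and then $\Lambda_\ell(x)\subset\tilde B_u$. This proves (ii).

Apply Lemma \ref{lem:exp} with $t=1/c_0$ to a union of $n$ cubes. It shows that $n$ given distinct indices are all resonant with probability at most $(Cc_0^{\theta/2})^n$, where $C$ does not depend on $c_0$. If $D(x)\ge r\ell$, the patch of $x$ contains a point at distance at least $r\ell/2$ from $x$. The cubes $\tilde B_u$ have side $5\ell$. Hence there are $n=\lceil r/10\rceil$ distinct resonant indices $u_1,\dots,u_n$ with $|u_1-u(x)|\le2$ and $|u_{i+1}-u_i|\le5$. There are at most $11^{dn}$ such sequences. Choosing $c_0$ so that $11^dCc_0^{\theta/2}\le e^{-10}$ proves (i). \qed

\subsection{Proof of Theorem \ref{thm:bridge}}

Let $C_0=\lceil7/c_*\rceil$ and $B=\Lambda_{C_0\alpha R}(x)$. Denote by $(e_n,\phi_n)$ the normalized eigenpairs of $h^B$; the eigenvalues are almost surely simple by \eqref{eq:Min}. Let $I'$ be the interval with the same center as $I$ and half its length.

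Consider the pairs $(z,n)$ with $z\in\Lambda_R(x)$ and $e_n\in I'$. Call such a pair \emph{bad} if
\[
\min\big(|\phi_n(x)|,|\phi_n(y)|\big)<e^{-2\alpha R}|\phi_n(z)| .
\]
Let $Z$ be the sum of $\phi_n(z)^2$ over all pairs, and $Z_{bad}$ the sum over the bad ones. We define $\caG(x,y,I)$ by four conditions:
\begin{itemize}
\item[(a)] $Z\ge1$;
\item[(b)] $Z_{bad}\le\frac12$;
\item[(c)] the eigenvalues of $h^B$ are more than $|B|^{-3}$ apart;
\item[(d)] $Q^B(x,\partial)\le e^{-6\alpha R}$.
\end{itemize}
Property (i) is clear.

\smallskip
\emph{Proof of (iii).} There are at most $|B|^2$ pairs. By (a) and (b), some pair that is not bad has $\phi_n(z)^2\ge\frac12|B|^{-2}$. Let $f$ be the bump of width $|B|^{-3}$ at $e_n$. For large $\ell$ it is supported in $I$, and $f(h^B)(x,y)=\phi_n(x)\phi_n(y)$ by (c). Lemma \ref{lem:local} and (d) give, for $\ell\ge\ell_0(\alpha)$,
\[
Q(x,y;I)\ge|f(h)(x,y)|\ge\tfrac12|B|^{-2}e^{-4\alpha R}-C|B|^3e^{-6\alpha R}\ge e^{-5\alpha R}.
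\]

\emph{Proof of (ii).} Below, $o(1)$ refers to $\ell\to\infty$ at fixed $\alpha$. Condition (c) fails with probability $o(1)$ by \eqref{eq:Min}. So does (d), because $\E\,Q^B(x,\partial)\le C|B|e^{-7\alpha R}$.

For (b), consider the rational function $g_{x,z}(E)=G^B(x,z;E)/G^B(z,z;E)$. It equals $1$ if $x=z$, and $-\sum_{u\sim z}G^{B\setminus z}(x,u;E)$ otherwise, so it does not depend on $\omega_z$. Comparing residues shows that $g_{x,z}(e_n)=\phi_n(x)/\phi_n(z)$ whenever $\phi_n(z)\ne0$. By \eqref{eq:avg} and Lemma \ref{lem:green} with $n=2R$,
\[
\E Z_{bad}\le\|\rho\|_\infty\sum_{z\in\Lambda_R(x)}\ \sum_{x'\in\{x,y\}}\int_{I'}\PP\big(|g_{x',z}(E)|<e^{-2\alpha R}\big)dE\le C\alpha^de^{-c\alpha}.
\]
Hence (b) fails with probability at most $Ce^{-c\alpha}$.

For (a), let $f$ be the bump of width $\ell^{-d}/4$ at the center of $I$, so that $f\le\chi_{I'}$. For $\ell\ge\alpha$, the cube $\Lambda_R(x)$ contains $\alpha-1$ disjoint cubes $\Lambda_\ell(u)$. The variables
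\[
Y_u=\sum_{z\in\Lambda_{\ell/2}(u)}f(h^{\Lambda_\ell(u)})(z,z)\ge0
\]
are i.i.d. By Lemma \ref{lem:local} and Assumption \ref{as:loc}, replacing $h^{\Lambda_\ell(u)}$ by $h$ or by $h^B$ changes $Y_u$ by at most $C\ell^{3d}e^{-c_*\ell/2}$ in $L^1(\PP)$. The first replacement and \eqref{eq:HM} give $\E Y_u\ge c$ for large $\ell$. The second gives $\PP(Z<\sum_uY_u-1)=o(1)$.

Lemma \ref{lem:exp} with $t=1$ gives $\E Y_u^2\le C$. So for a small constant $\theta>0$,
\[
\E e^{-\theta Y_u}\le1-\theta\,\E Y_u+\theta^2\,\E Y_u^2\le e^{-c}.
\]
It follows that $\PP(\sum_uY_u<2)\le Ce^{-c\alpha}$, and (a) fails with probability at most $Ce^{-c\alpha}+o(1)$. Taking $\ell_0(\alpha)$ large absorbs the terms $o(1)$. \qed

\section{Weak coupling theory in infinite volume}\label{sec:weak}

In this section $\omega$ is fixed, with $\psi_j\in\ell^1$ for all $j$ and with rationally independent eigenvalues. We assume $0<\lambda\le1$. Constants may depend on $\beta$, but not on $\lambda$, $\Lambda$ or $t$.

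\subsection{A local Born--Markov estimate}

We contract one phonon exactly and keep the full evolution everywhere else, as in the error estimates of Nathan and Rudner \cite{NR}. Doing so at a single site gives bounds that are uniform in the volume. Set
\[
B_x=\int_0^\infty\Gamma(u)\,n_x(-u)\,du\in\fA .
\]

\begin{lemma}\label{lem:BM}
For $x\in\Lambda$ and $t\ge0$,
\[
\|b_x(t)\Psi_t\|\le\lambda\|\Gamma\|_1,\qquad\|b_x(t)\Psi_t+i\lambda B_x(t)\Psi_t\|\le\lambda\,\epsilon(\lambda,t),
\]
where
\[
\epsilon(\lambda,t)=\int_0^\infty|\Gamma(u)|\min(2,C\lambda ue^{Cu})\,du+\int_t^\infty|\Gamma(u)|\,du .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:ccr}, the derivative of $U(t,u)b_x(t)\Psi_u$ in $u$ is $-i\lambda\Gamma(t-u)U(t,u)n_x(u)\Psi_u$. Since $b_x(t)\Psi_0=0$,
\begin{equation}\label{eq:pull}
b_x(t)\Psi_t=-i\lambda\int_0^t\Gamma(u)\,U(t,t-u)\,n_x(t-u)\Psi_{t-u}\,du .
\end{equation}
This gives the first bound. As $\|b_x(t)^*\Psi_t\|^2=\|b_x(t)\Psi_t\|^2+\Gamma(0)$, it also gives $\|q_x(t)\Psi_t\|\le C$.

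For $A\in\fA$, differentiating $U(t,t')A\Psi_{t'}$ in $t'$ now yields
\[
\|A\Psi_t-U(t,t-u)A\Psi_{t-u}\|\le C\lambda\int_{t-u}^t\sum_y\|[n_y(t'),A]\|\,dt'.
\]
Take $A=n_x(t-u)$. We have $\|[n_y(t'),n_x(t'')]\|\le2|e^{i(t'-t'')h}(x,y)|$, and $h$ is bounded on $\ell^1$. So the right side is at most $C\lambda ue^{Cu}$. The left side is also at most $2$. Inserting this in \eqref{eq:pull} gives the second bound.
\end{proof}

For a fixed $A\in\fA$, the equation of motion reads
\begin{equation}\label{eq:eom}
\frac d{dt}\langle\Psi_t,A\Psi_t\rangle=i\lambda\sum_{x\in\Lambda}\Big(\langle\Psi_t,[n_x(t),A]\,b_x(t)\Psi_t\rangle+\langle b_x(t)\Psi_t,[n_x(t),A]\Psi_t\rangle\Big).
\end{equation}
Let $A$ be a monomial. Then $\|[n_x(t),A]\|=\|[n_x,A]\|$. This is summable in $x$, because $\|[n_x,\hat a_j]\|=|\psi_j(x)|$. By Lemma \ref{lem:BM},
\begin{equation}\label{eq:Lip}
\Big|\frac d{d\tau}\langle\Psi_{\tau/\lambda^2},A\Psi_{\tau/\lambda^2}\rangle\Big|\le C_A .
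\end{equation}

\subsection{Averaging over the fast oscillations}

\begin{lemma}\label{lem:osc}
For $A\in\fA$ and $w\in L^1(0,\infty)$, we have $\int_0^\infty w(\tau)\varrho_{\tau/\lambda^2}(A-\bar A)\,d\tau\to0$ as $\lambda\downarrow0$, uniformly in $\Lambda$.
\end{lemma}

\begin{proof}
The integral is bounded by $2\|w\|_1\|A\|$. So we may assume that $w\in C_c^1(0,\infty)$ and that $A$ is a monomial with frequency $\xi\ne0$. Then $\bar A=0$ and $\varrho_t(A)=e^{i\xi t}\langle\Psi_t,A\Psi_t\rangle$. Integration by parts and \eqref{eq:Lip} show that the integral is $O(\lambda^2)$.
\end{proof}

For a real cylinder function $F$, define the norm convergent sum
\[
\caR(F)=\sum_{x\in\Z^d}\big([n_x,F]B_x+h.c.\big).
\]

\begin{lemma}\label{lem:R}
The time average \eqref{eq:mean} of $\caR(F)$ is $\caL F$.
\end{lemma}

\begin{proof}
Let $\hat\Gamma(\xi)=\int_0^\infty\Gamma(u)e^{i\xi u}du$. By Fourier inversion, $2\operatorname{Re}\hat\Gamma=2\pi J_\beta$. The series $a_x=\sum_j\psi_j(x)\hat a_j$ converges in norm. Hence
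\[
n_x=\sum_{j',k'}\psi_{j'}(x)\psi_{k'}(x)\,\hat a_{j'}^*\hat a_{k'},\qquad B_x=\sum_{j,k}\psi_j(x)\psi_k(x)\,\hat\Gamma(E_j-E_k)\,\hat a_k^*\hat a_j,
\]
as norm limits of the square partial sums. The operator $[\hat a_{j'}^*\hat a_{k'},F]\,\hat a_k^*\hat a_j$ vanishes if $j'=k'$. Otherwise its frequency $E_{j'}-E_{k'}+E_k-E_j$ is zero only for $(j',k')=(j,k)$, by rational independence. In that case
\[
[\hat a_j^*\hat a_k,F]\,\hat a_k^*\hat a_j=\eta_j(1-\eta_k)\big(F(\eta^{jk})-F(\eta)\big).
\]
Summing over $x$ and adding the adjoint gives \eqref{eq:gen}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:kin}}

Take any sequence along which $\lambda\downarrow0$ and $\Lambda\uparrow\Z^d$. By \eqref{eq:Lip} and the Arzel\`a--Ascoli theorem, it has a subsequence along which $\varrho_{\tau/\lambda^2}(F)$ converges locally uniformly for every $F\in C(X)$. Call the limit $\mu_\tau(F)$. Each $\mu_\tau$ is a probability measure on $X$.

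Let $F$ be a real cylinder function. Since $F(t)=F$, equation \eqref{eq:eom} and Lemma \ref{lem:BM} give
\[
\Big|\frac d{d\tau}\varrho_{\tau/\lambda^2}(F)-\varrho_{\tau/\lambda^2}(\caR(F))\Big|\le C_F\,\epsilon(\lambda,\tau/\lambda^2)+C\sum_{x\notin\Lambda}\|[n_x,F]\| .
\]
The right side is bounded and tends to zero for each $\tau>0$. We integrate and use Lemmas \ref{lem:osc} and \ref{lem:R} to obtain
\[
\mu_\tau(F)=\varrho(F)+\int_0^\tau\mu_{\tau'}(\caL F)\,d\tau'.
\]
The cylinder functions form a core, so this identity holds on the whole domain of $\caL$. It implies $\int_0^\infty e^{-s\tau}\mu_\tau((s-\caL)F)\,d\tau=\varrho(F)$ for $s>0$. Choose $F=(s-\caL)^{-1}F'$ with $F'\in C(X)$. Then the continuous functions $\mu_\tau(F')$ and $\varrho(e^{\tau\caL}F')$ have the same Laplace transform, and hence coincide.

The limit is thus the same along all subsequences, which proves (i). Part (ii) follows from (i) and Lemma \ref{lem:osc}. \qed

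\section{Derivation of Mott's law}\label{sec:Mott}

We first reduce Theorem \ref{thm:main} to three statements about a variational problem, and then prove these statements.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The time average of $N_L$ is
\[
\bar N_L=\sum_j\varphi_j\eta_j\in\caD,\qquad\varphi_j:=\sum_x\psi_j(x)^2\varphi_L(x).
\]
Since $w_s(0)=0$, an integration by parts in \eqref{eq:sigmam} produces no boundary term. Theorem \ref{thm:kin}(ii) then gives, almost surely,
\[
\lim_{\lambda,\Lambda}\lambda^{-2}\sigma_m=\frac1{vL^{d-2}\|\nabla\varphi\|_2^2}\int_0^\infty w_s'(\tau)\,\varrho^v(e^{\tau\caL}\bar N_L)\,d\tau .
\]
We expand in $v$ by Lemma \ref{lem:Gibbs}. Terms that are constant in $\tau$ drop out, because $\int w_s'=0$. As $\nu$ is invariant, we find
\begin{equation}\label{eq:lin}
\lim_{v\to0}\lim_{\lambda,\Lambda}\lambda^{-2}\sigma_m=\beta\,\frac{\int_0^\infty w_s'(\tau)\langle\bar N_L,e^{\tau\caL}\bar N_L\rangle d\tau}{L^{d-2}\|\nabla\varphi\|_2^2}=\beta\,\frac{2\caK_L(s)-\caK_L(2s)}{L^{d-2}\|\nabla\varphi\|_2^2},
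\end{equation}
where
\begin{equation}\label{eq:K}
\caK_L(s)=\Big\langle\bar N_L,\frac{-s\caL}{s-\caL}\bar N_L\Big\rangle=s^2\int_0^\infty e^{-s\tau}\langle\bar N_L,(1-e^{\tau\caL})\bar N_L\rangle\,d\tau .
\end{equation}
Completing the square, and using that $\caD$ is a core, we also have
\begin{equation}\label{eq:var}
\caK_L(s)=\inf\big\{\caE(F)+s\|F-\bar N_L\|_\nu^2:\ F\in\caD\text{ real}\big\}.
\end{equation}

By Proposition \ref{prop:limit}, the limit
\begin{equation}\label{eq:k}
k(s)=\lim_{L\to\infty}\frac{\E\,\caK_L(s)}{L^{d-2}\|\nabla\varphi\|_2^2}
\end{equation}
exists and does not depend on $\varphi$. By \eqref{eq:var}, it is non-negative and non-decreasing in $s$. Hence \eqref{eq:lin} shows that the limit \eqref{eq:sigma} exists and equals $\beta k(0+)$.

From now on we fix the scale
\begin{equation}\label{eq:ell}
\ell=\lceil\beta^{1/(d+1)}\rceil,\qquad\text{so that}\quad c\ell\le\beta\ell^{-d}\le\ell .
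\end{equation}
For large $\beta$, Propositions \ref{prop:upper} and \ref{prop:lower} give $e^{-C\ell}\le k(0+)\le C\ell^{d+2}e^{-c\ell}$. The theorem follows.
\end{proof}

\subsection{The macroscopic limit}

For a finitely supported $g:\Z^d\to\R$, write $\bar n(g)=\sum_xg(x)\bar n_x$. Let
\[
M_\beta(x,y)=\sum_je^{-\beta|E_j-E_F|}\psi_j(x)^2\psi_j(y)^2\le M(x,y).
\]

\begin{lemma}\label{lem:linear}
$\caE(\bar n(g))\le C\sum_{x,y}M_\beta(x,y)(g(x)-g(y))^2$.
\end{lemma}

\begin{proof}
If $E_j>E_k$, then $p_j(1-p_k)\le e^{-\beta(E_j-E_F)_+-\beta(E_F-E_k)_+}$. By the symmetry of $\kappa$, for all $j\ne k$,
\[
\kappa_{jk}\le CW_{jk}\,e^{-\beta\max(|E_j-E_F|,|E_k-E_F|)}.
\]
Let $g_j=\sum_y\psi_j(y)^2g(y)$, so that $D_{jk}\bar n(g)=g_k-g_j$. Insert the definition of $W_{jk}$ in \eqref{eq:Dir}. In the term with index $x$, use $(g_j-g_k)^2\le2(g_j-g(x))^2+2(g_k-g(x))^2$. Since $\sum_k\psi_k(x)^2=1$,
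\[
\caE(\bar n(g))\le C\sum_{x,j}e^{-\beta|E_j-E_F|}\psi_j(x)^2(g_j-g(x))^2 .
\]
Finally, $(g_j-g(x))^2\le\sum_y\psi_j(y)^2(g(y)-g(x))^2$ by Jensen's inequality.
\end{proof}

We note that
\begin{equation}\label{eq:grad}
\sum_x(\varphi_L(x+z)-\varphi_L(x))^2\le C|z|^2L^{d-2}.
\end{equation}
Together with \eqref{eq:M}, this gives
\begin{equation}\label{eq:Ups}
\E\,\Upsilon_L\le CL^{d-2},\qquad\Upsilon_L:=\sum_{x,y}M(x,y)(\varphi_L(x)-\varphi_L(y))^2 .
\end{equation}

\begin{prop}\label{prop:limit}
The limit \eqref{eq:k} exists and does not depend on $\varphi$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:linear} and \eqref{eq:Ups},
\begin{equation}\label{eq:dom}
0\le\E\langle\bar N_L,(1-e^{\tau\caL})\bar N_L\rangle\le\tau\,\E\,\caE(\bar N_L)\le C\tau L^{d-2}.
\end{equation}
In view of \eqref{eq:K} and dominated convergence, it suffices to treat a fixed $\tau$. By translation invariance we may define $S(x-y)=\E\langle\bar n_x,(1-e^{\tau\caL})\bar n_y\rangle$.

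We claim that $\sum_z(1+|z|^2)|S(z)|<\infty$. For a product measure, the martingale decomposition gives $|\Cov_\nu(F,F')|\le\sum_j\osc_jF\,\osc_jF'$. By \eqref{eq:Lig},
\[
|\Cov_\nu(\bar n_x,e^{\tau\caL}\bar n_y)|\le\sum_{j,k}\psi_j(x)^2(e^{C\tau W})_{jk}\psi_k(y)^2=(Me^{C\tau M})(x,y).
\]
Hence $|S(z)|\le2\,\E(Me^{C\tau M})(0,z)$. Consider the Markov chain with transition matrix $M$, started at $0$. Since $M$ is translation covariant and doubly stochastic, its $(i+1)$-st step has the averaged second moment
\[
\E\sum_{y,z}M^i(0,y)M(y,y+z)|z|^2=\E\sum_{y,z}M^i(-y,0)M(0,z)|z|^2=\E\sum_zM(0,z)|z|^2\le C .
\]
Therefore $\E\sum_z|z|^2M^n(0,z)\le Cn^2$, and the claim follows.

The expectation in \eqref{eq:dom} equals
\[
\Big(\sum_zS(z)\Big)\sum_x\varphi_L(x)^2-\frac12\sum_zS(z)\sum_x(\varphi_L(x+z)-\varphi_L(x))^2 .
\]
The second term is $O(L^{d-2})$ by \eqref{eq:grad}, so \eqref{eq:dom} forces $\sum_zS(z)=0$. After division by $L^{d-2}$, the second term converges to $-\frac12\sum_zS(z)\int(z\cdot\nabla\varphi)^2$. The function $S$ is invariant under permutations and reflections of the coordinates. So this limit is $\|\nabla\varphi\|_2^2$ times a number that does not depend on $\varphi$.
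\end{proof}

In the rest of the section we fix $\varphi$ such that $\varphi(x)=x_1$ on $[0,1]^d$.

\subsection{Upper bound}

\begin{prop}\label{prop:upper}
With $\ell$ as in \eqref{eq:ell}, $k(s)\le C\ell^{d+2}(e^{-c\ell}+s)$.
\end{prop}

\begin{proof}
We flatten the profile on the patches of Theorem \ref{thm:patch}. Let $x_\gamma$ be the lexicographically first site of $\caT_\gamma$. Set $g=\varphi_L(x_\gamma)$ on $\caT_\gamma$, and $g=\varphi_L$ outside the patches. Almost surely all patches are finite, so $g$ has finite support.

The difference $\zeta=g-\varphi_L$ satisfies $|\zeta(x)|\le CD(x)/L$, and it vanishes unless $D(x)\ge\dist(x,\supp\varphi_L)$. Write $\|\cdot\|_q$ for the norm of $L^q(\PP)$. For $L\ge\ell$, Theorem \ref{thm:patch}(i) and \eqref{eq:grad} give
\begin{equation}\label{eq:zeta}
\sum_x\|\zeta(x)\|_4^2\le C\ell^2L^{d-2},\qquad\sum_x\|g(x+z)-g(x)\|_4^2\le C(\ell^2+|z|^2)L^{d-2}.
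\end{equation}

In \eqref{eq:var} we take $F=\bar n(g)-\nu(\bar n(\zeta))$. Then
\[
\|F-\bar N_L\|_\nu^2\le\sum_j\Big(\sum_x\psi_j(x)^2\zeta(x)\Big)^2\le\sum_x\zeta(x)^2,
\]
and the expectation of this is at most $C\ell^2L^{d-2}$.

It remains to estimate $\caE(F)$. Suppose that $|x-y|\le\ell$ and $g(x)\ne g(y)$. Then $\Lambda_\ell(x)$ does not lie in a single patch. By Theorem \ref{thm:patch}(ii), every state with $|E_j-E_F|\le c_0\ell^{-d}$ satisfies
\[
\psi_j(y)^2\le1\le2\sum_{|z-x|>\ell}\psi_j(z)^2 .
\]
Every other state has $e^{-\beta|E_j-E_F|}\le e^{-c\ell}$, by \eqref{eq:ell}. Thus, whenever $g(x)\ne g(y)$,
\[
M_\beta(x,y)\le\tilde M(x,y):=\begin{cases}e^{-c\ell}+2\sum_{|z-x|>\ell}M(x,z),&|x-y|\le\ell,\\ M(x,y),&|x-y|>\ell.\end{cases}
\]
Since $M$ is stochastic, \eqref{eq:M} gives $\|\tilde M(x,y)\|_2\le Ce^{-c\max(\ell,|x-y|)}$. Lemma \ref{lem:linear}, the Cauchy--Schwarz inequality and \eqref{eq:zeta} now yield
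\[
\E\,\caE(F)\le CL^{d-2}\sum_z(\ell^2+|z|^2)e^{-c\max(\ell,|z|)}\le C\ell^{d+2}e^{-c\ell}L^{d-2}.\qedhere
\]
\end{proof}

\subsection{Lower bound}

Here we have to bound \eqref{eq:var} for all $F$. Restricting the infimum to linear functions of the occupation numbers would give the resistor network approximation, which overestimates the conductivity.

We use two results from percolation theory. First, a bond percolation on $\Z^2$ with a given finite range of dependence dominates independent percolation with parameter $3/4$, provided that each bond is open with probability close enough to $1$ \cite{LSS}. Second, for that independent percolation, the rectangle $[0,n+1]\times[0,n]$ has at least $cn$ edge-disjoint open left-right crossings with probability at least $1-e^{-cn}$ \cite[Lemma 11.22]{Gr}.

\begin{prop}\label{prop:lower}
For large $\beta$ and all $s>0$, $k(s)\ge e^{-C\ell}$.
\end{prop}

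\begin{proof}
Let $I_+=E_F+[\ell^{-d},2\ell^{-d}]$ and $I_-=E_F-[\ell^{-d},2\ell^{-d}]$. By \eqref{eq:ell}, and because $J_\beta(\xi)\ge J(\xi)\ge c\xi^p$ for $0<\xi\le1$,
\begin{equation}\label{eq:win}
\begin{aligned}
\min(p_j,1-p_j)&\ge e^{-C\ell}&&\text{if }E_j\in I_+\cup I_-,\\
\kappa_{jk}&\ge e^{-C\ell}W_{jk}&&\text{if }E_j\in I_+,\ E_k\in I_- .
\end{aligned}
\end{equation}

\emph{Step 1: A family of paths.} In the notation of Theorem \ref{thm:bridge}, let $R=\alpha\ell$ and $K=C_0\alpha$. Call a bond $\{x,y\}$ of the lattice $R\Z^d$ a \emph{bridge} if both events $\caG(x,y,I_\pm)$ occur, where $x$ is the lexicographically first endpoint. Call a bond of $KR\Z^d$ \emph{open} if the $K$ bonds of $R\Z^d$ that it consists of are bridges.

A bond is open with probability at least $1-C\alpha e^{-c\alpha}$, and sets of bonds more than $2KR$ apart are independent. We fix $\alpha$ so large that the domination result applies in every plane parallel to the first two axes. This choice does not depend on $\ell$. We take $\beta$ so large that $\ell\ge\ell_0(\alpha)$, and from now on treat $\alpha$ and $K$ as constants.

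Let $L=(n+1)KR$. Apply the crossing estimate in $(n+1)^{d-2}$ parallel planes of $KR\Z^d$ that meet $[0,L]^d$. For large $n$, with probability at least $\frac12$, we obtain $cn^{d-1}$ edge-disjoint self-avoiding paths of bridges in $[0,L]^d$ from $\{x_1=0\}$ to $\{x_1=L\}$. We work on this event. The paths have at most $Cn^d$ bonds in total, so at least half of them have length at most $Cn$. We keep only these. A site lies on at most $4$ of them.

For each of these paths and each integer $0\le i\le L/(4R)$, select a subpath that joins the hyperplanes $\{x_1=iR\}$ and $\{x_1=L-iR\}$. This gives a family $\caP$ of at least $cn^d$ paths with the following properties:
\begin{itemize}
\item each path has length at most $Cn$;
\item the values of $\varphi_L$ at its two endpoints differ by at least $\frac12$;
\item each site lies on at most $Cn$ paths, and is an endpoint of at most $4$.
\end{itemize}

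\emph{Step 2: An inequality for one path.} Fix a real $F\in\caD$ and set $F'=F-\bar N_L$. Expand $F'$ in the orthonormal basis of $L^2(\nu)$ formed by the finite products of the variables $(\eta_j-p_j)/\sqrt{p_j(1-p_j)}$. Let $f_j$ and $f_{jk}$ be the coefficients of degree one and two, and set
\[
\Phi_j=f_j^2+\sum_{k\ne j}f_{jk}^2,\qquad\text{so that}\quad\sum_j\Phi_j\le2\|F'\|_\nu^2 .
\]
The number $\nu(D_{jk}F')$ is a difference of two values of the conditional expectation $\nu(F'\,|\,\eta_j,\eta_k)$. By \eqref{eq:win},
\begin{equation}\label{eq:Walsh}
|\nu(D_{jk}F')|^2\le e^{C\ell}(\Phi_j+\Phi_k)\qquad\text{if }E_j,E_k\in I_+\cup I_- .
\end{equation}
We also define
\begin{equation}\label{eq:Ex}
\caE_x=\sum_{E_j\in I_+,\,E_k\in I_-}\psi_j(x)^2\psi_k(x)^2\|D_{jk}F\|_\nu^2,\qquad\text{so that}\quad\sum_x\caE_x\le e^{C\ell}\caE(F)
\end{equation}
by \eqref{eq:win} and \eqref{eq:Dir}.

Let $(y_0,\dots,y_m)\in\caP$. For $1\le i\le m$, let $I_i=I_+$ if $i$ is even and $I_i=I_-$ if $i$ is odd. Define a probability distribution on the eigenstates by
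\[
\pi_i(j)=Z_i^{-1}\chi_{I_i}(E_j)\min\big(\psi_j(y_{i-1})^2,\psi_j(y_i)^2\big),
\]
where $Z_i$ is the normalization. The Cauchy--Schwarz inequality gives $Q(y_{i-1},y_i;I_i)^2\le2Z_i$. Since the bond is a bridge,
\begin{equation}\label{eq:pi}
\pi_i(j)\le e^{C\ell}\chi_{I_i}(E_j)\min\big(\psi_j(y_{i-1})^2,\psi_j(y_i)^2\big).
\end{equation}

Draw $j_1,\dots,j_m$ independently from $\pi_1,\dots,\pi_m$. With the convention $D_{jj}=0$,
\[
\varphi_{j_m}-\varphi_{j_1}=\nu(D_{j_1j_m}\bar N_L)=\nu(D_{j_1j_m}F)-\nu(D_{j_1j_m}F').
\]
Erasing loops from $j_1,\dots,j_m$ leaves a sequence of distinct states with the same endpoints, whose steps are among the original steps. Lemma \ref{lem:move} and \eqref{eq:win} therefore give
\[
\frac12\le|\varphi_L(y_0)-\varphi_{j_1}|+|\varphi_L(y_m)-\varphi_{j_m}|+|\nu(D_{j_1j_m}F')|+e^{C\ell}\sum_{i=1}^{m-1}\|D_{j_ij_{i+1}}F\|_\nu .
\]
We square this, use \eqref{eq:Walsh} and $m\le Cn$, and average over the $j_i$. By \eqref{eq:pi}, the pair $(j_i,j_{i+1})$ takes the value $(j,k)$ with probability at most $e^{C\ell}\psi_j(y_i)^2\psi_k(y_i)^2$, and its two energies lie in opposite windows. We obtain
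\begin{equation}\label{eq:path}
e^{-C\ell}\le\sum_{x\in\{y_0,y_m\}}\sum_j\psi_j(x)^2\big((\varphi_L(x)-\varphi_j)^2+\Phi_j\big)+n\sum_{i=1}^{m-1}\caE_{y_i}.
\end{equation}

\emph{Step 3: Summation.} By Jensen's inequality, $\sum_{x,j}\psi_j(x)^2(\varphi_L(x)-\varphi_j)^2\le\Upsilon_L$. Summing \eqref{eq:path} over $\caP$, and using Step 1 and \eqref{eq:Ex}, we get
\[
e^{-C\ell}n^d\le\Upsilon_L+\|F-\bar N_L\|_\nu^2+n^2\caE(F).
\]
If $sn^2\ge1$, the infimum over $F$ gives $\caK_L(s)\ge e^{-C\ell}n^{d-2}-n^{-2}\Upsilon_L$. This holds with probability at least $\frac12$, and $\caK_L(s)\ge0$ always. By \eqref{eq:Ups},
\[
L^{2-d}\,\E\,\caK_L(s)\ge\tfrac12e^{-C\ell}(n/L)^{d-2}-Cn^{-2}.
\]
As $n\to\infty$, the ratio $n/L$ tends to $(K\alpha\ell)^{-1}$, and the proposition follows.
\end{proof}

\appendix

\section{Rational independence of the eigenvalues}\label{app:ind}

In finite volume, a linear relation among eigenvalues can be excluded by analyticity in $\omega$. That argument is not available for dense point spectrum. Comparing the gradients $\psi_j(x)^2$ of the eigenvalues is an idea familiar from Klopp's decorrelation estimates \cite{Kl}. We combine it with a count of transcendence degrees, which works in every dimension.

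\begin{thm}\label{thm:ind}
Let $d\ge1$ and let Assumptions \ref{as:dis}--\ref{as:loc} hold. Almost surely, the eigenvalues of $h$ are linearly independent over $\mathbb Q$.
\end{thm}

\begin{proof}
Fix non-zero integers $m_1,\dots,m_n$. It suffices to show that, almost surely, there are no distinct eigenvalues $E_1,\dots,E_n$ with
\begin{equation}\label{eq:rel}
\sum_im_iE_i=0 .
\end{equation}
We denote the corresponding eigenfunctions by $\psi_1,\dots,\psi_n$.

\smallskip
\emph{Step 1: Almost surely, \eqref{eq:rel} implies}
\begin{equation}\label{eq:sq}
\sum_im_i\psi_i(x)^2=0\qquad\text{for all }x\in\Z^d .
\end{equation}
Fix $x$ and the potential away from $x$, and write $t=\omega_x$. Let $S$ be the set of $t$ for which there are real normalized eigenvectors $\psi_i^t$, with eigenvalues $E_i^t$, such that \eqref{eq:rel} holds and \eqref{eq:sq} fails at $x$. Choose such vectors for each $t\in S$. For $t,t'\in S$,
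\[
(E_i^{t'}-E_i^t)\langle\psi_i^t,\psi_i^{t'}\rangle=(t'-t)\,\psi_i^t(x)\psi_i^{t'}(x).
\]
Suppose that $S$ is uncountable. Since $\ell^2(\Z^d)$ is separable, there are $t\in S$ and a sequence of points $t'\in S\setminus\{t\}$ along which $\psi_i^{t'}\to\psi_i^t$ for all $i$. Along this sequence,
\[
0=\sum_im_i\frac{E_i^{t'}-E_i^t}{t'-t}\longrightarrow\sum_im_i\psi_i^t(x)^2\ne0,
\]
which is absurd. So $S$ is countable, and the claim follows from Fubini's theorem.

\smallskip
\emph{Step 2: A cube in which the potential is free.} Almost surely, the $\omega_x$ are algebraically independent over $\mathbb Q$ and no eigenfunction has a zero. We show that \eqref{eq:sq} is then impossible.

Let $e$ be the first unit vector. The eigenvalue equation is a recursion in the first coordinate:
\begin{equation}\label{eq:rec}
\psi_i(x+e)=(E_i-\omega_x)\psi_i(x)-\psi_i(x-e)-\sum_{y\sim x,\ y_1=x_1}\psi_i(y).
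\end{equation}
Write $\Lambda_R=\Lambda_R(0)$. Let $\mathbb F$ be the field generated by the $E_i$ and by the values $\psi_i(y)$ with $y\in\Lambda_{R+1}\setminus\Lambda_{R-1}$. Its transcendence degree over $\mathbb Q$ is at most $CnR^{d-1}$. Let $\mathbb F_k=\mathbb F(\omega_y:y\in\Lambda_R,\ y_1<k)$. By \eqref{eq:rec} and induction on $k$,
\begin{equation}\label{eq:field}
\psi_i(y)\in\mathbb F_k\qquad\text{for }y\in\Lambda_{R+1},\ y_1\le k .
\end{equation}

Order $\Lambda_R$ lexicographically. Call a site $x$ \emph{tied} if $\omega_x$ is algebraic over $\mathbb F(\omega_y:y<x)$. The field $\mathbb F(\omega_y:y\in\Lambda_R)$ has transcendence degree at least $|\Lambda_R|$. This degree equals that of $\mathbb F$ plus the number of sites that are not tied. Hence at most $CnR^{d-1}$ sites are tied.

For large $R$ there is therefore a cube $\Lambda_{n+2}(z)\subset\Lambda_{R-1}$ without tied sites. The numbers
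\begin{equation}\label{eq:free}
\omega_y,\qquad y\in\Lambda_{n+2}(z),\ y_1\ge z_1,
\end{equation}
are then algebraically independent over $\mathbb F_{z_1}$.

\smallskip
\emph{Step 3: Comparing coefficients.} Let $0\le k\le n$. By \eqref{eq:field}, iterating \eqref{eq:rec} expresses $\psi_i(z+(k+1)e)$ as a polynomial in the variables \eqref{eq:free}, with coefficients in $\mathbb F_{z_1}$. By their independence, \eqref{eq:sq} at $x=z+(k+1)e$ holds as an identity of polynomials.

The variable $\omega_z$ enters only through the term $-\omega_z\psi_i(z)$ in $\psi_i(z+e)$. So $\psi_i(z+(k+1)e)$ is affine in $\omega_z$, with slope $-\psi_i(z)T_k(E_i)$. Here $T_k(E)$ is the value at $z+(k+1)e$ of the solution of \eqref{eq:rec} at energy $E$ that vanishes on $\{x_1=z_1\}$ and equals $\delta_{z+e}$ on $\{x_1=z_1+1\}$. From \eqref{eq:rec}, $T_k$ is a monic polynomial in $E$ of degree $k$, and $\partial T_k/\partial\omega_{z+ke}=-T_{k-1}$ for $k\ge1$.

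We take the coefficient of $\omega_z^2$ in the identity, and for $k\ge1$ differentiate it in $\omega_{z+ke}$. This gives
\[
\sum_im_i\psi_i(z)^2\,T_k(E_i)^2=0,\qquad\sum_im_i\psi_i(z)^2\,T_k(E_i)T_{k-1}(E_i)=0 .
\]
Thus the functional $P\mapsto\sum_im_i\psi_i(z)^2P(E_i)$ annihilates a monic polynomial of each degree from $0$ to $2n$, and hence all polynomials of degree at most $2n$. As the $E_i$ are distinct, $\psi_i(z)=0$ for every $i$. This is a contradiction.
\end{proof}

\section{Auxiliary results}\label{app:aux}

\begin{lemma}\label{lem:Gibbs}
For $F\in C(X)$,
\[
\big|\varrho^v(F)-\nu(F)-v\beta\Cov_\nu(\bar N_L,F)\big|\le3v^2\beta^2\|\varphi_L\|_{\ell^1}^2\|F\|_\infty .
\]
\end{lemma}

\begin{proof}
We may assume that $F$ is a cylinder function. Let $\Pi_n$ be the projection onto the span of $\psi_1,\dots,\psi_n$. Define $\varrho^{v,n}$ like $\varrho^v$, with $\Pi_n\varphi_L\Pi_n$ in place of $\varphi_L$. Since $\varphi_L$ has finite rank, $\Pi_n\varphi_L\Pi_n\to\varphi_L$ in norm, and so $\varrho^{v,n}(F)\to\varrho^v(F)$.

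For large $n$ we have $\varrho^{v,n}(F)=Z_F(v)/Z_1(v)$, where $Z_F(v)=\tr(e^{-\beta(H_n-vA_n)}F)$. The trace is over the Fock space of the first $n$ modes, and
\[
H_n=\sum_{j\le n}(E_j-E_F)\eta_j,\qquad A_n=\sum_x\varphi_L(x)\,a(\Pi_n\delta_x)^*a(\Pi_n\delta_x),\qquad\|A_n\|\le\|\varphi_L\|_{\ell^1}.
\]
Duhamel's formula and H\"older's inequality give $|Z_F^{(k)}(v)|\le(\beta\|A_n\|)^k\|F\|_\infty Z_1(v)$. So the second derivative of $Z_F/Z_1$ is bounded by $6\beta^2\|A_n\|^2\|F\|_\infty$. Since $F$ commutes with $H_n$, the first derivative at $v=0$ is $\beta\Cov_\nu(\sum_{j\le n}\varphi_j\eta_j,F)$. Apply Taylor's formula and let $n\to\infty$.
\end{proof}

The last statement is a weak form of the moving particle lemma; compare \cite{Q,FMa}. What matters for us is that the constant is polynomial in $\theta^{-1}$ and does not depend on $m$.

\begin{lemma}\label{lem:move}
Let $j_1,\dots,j_m$ be distinct states with $\theta\le p_{j_i}\le1-\theta$, where $\theta>0$. For $F\in C(X)$,
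\[
|\nu(D_{j_1j_m}F)|\le2\theta^{-6}\sum_{i=1}^{m-1}\|D_{j_ij_{i+1}}F\|_\nu .
\]
\end{lemma}

\begin{proof}
Label the states $1,\dots,m$. By conditioning on all other coordinates and Jensen's inequality, we may assume that $F$ depends only on these states. We regard $F$ as a function of the set of occupied states.

Let $Y=\{1=y_0<\dots<y_r=m\}$ consist of $1$, $m$, and the states in between that are occupied in a sample from $\nu$. For $y_l\le i<y_{l+1}$, set $S_i=Y\setminus\{y_l,y_{l+1}\}$. This set contains neither $i$ nor $i+1$, and $(D_{i,i+1}F)(S_i)=F(S_i\cup\{i+1\})-F(S_i\cup\{i\})$. The sum of these terms over $y_l\le i<y_{l+1}$ is $F(Y\setminus\{y_l\})-F(Y\setminus\{y_{l+1}\})$. Summing over $l$ gives
\begin{equation}\label{eq:tele}
F(Y\setminus\{1\})-F(Y\setminus\{m\})=\sum_{i=1}^{m-1}(D_{i,i+1}F)(S_i).
\end{equation}
The expectation of the left side is $\nu(D_{1m}F)$.

We compare the law of $S_i$ with the marginal $\nu_i$ of $\nu$ on the coordinates other than $i$ and $i+1$. If $S_i=S$, then $Y=S\cup\{a,b\}$ with $a\le i<b$ and $S\cap[a,b]=\emptyset$. Each such $Y$ has probability at most $\theta^{-4}\nu_i(S)$, because every factor of $\nu_i(S)$, except possibly those of $1,m,a,b$, also occurs in the probability of $Y$. So the law of $S_i$ has density at most $\theta^{-4}A(S)B(S)$ with respect to $\nu_i$, where
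\[
A(S)=\#\{1\le a\le i:S\cap[a,i]=\emptyset\},\qquad B(S)=\#\{i<b\le m:S\cap[i+1,b]=\emptyset\}.
\]
Under $\nu_i$ the variables $A$ and $B$ are independent, and each exceeds $k$ with probability at most $(1-\theta)^k$. Their second moments are thus at most $2\theta^{-2}$, and the density has norm at most $2\theta^{-6}$ in $L^2(\nu_i)$. Take the expectation of \eqref{eq:tele} and apply the Cauchy--Schwarz inequality to each term.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} M. Aizenman and S. Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, \emph{Comm. Math. Phys.} \textbf{157} (1993), 245--278.

\bibitem{AW} M. Aizenman and S. Warzel, \emph{Random Operators}, Graduate Studies in Mathematics \textbf{168}, AMS, 2015.

\bibitem{AHL} V. Ambegaokar, B. I. Halperin and J. S. Langer, Hopping conductivity in disordered systems, \emph{Phys. Rev. B} \textbf{4} (1971), 2612--2620.

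\bibitem{ABS} G. Androulakis, J. Bellissard and C. Sadel, Dissipative dynamics in semiconductors at low temperature, \emph{J. Stat. Phys.} \textbf{147} (2012), 448--486.

\bibitem{BHS} J. Bellissard, P. D. Hislop and G. Stolz, Correlation estimates in the Anderson model, \emph{J. Stat. Phys.} \textbf{129} (2007), 649--662.

\bibitem{Da} E. B. Davies, Markovian master equations, \emph{Comm. Math. Phys.} \textbf{39} (1974), 91--110.

\bibitem{DEF} W. De Roeck, A. Elgart and M. Fraas, Derivation of Kubo's formula for disordered systems at zero temperature, \emph{Invent. Math.} \textbf{235} (2024), 489--568.

\bibitem{F} A. Faggionato, Mott's law for the v.r.h. random resistor network and for Mott's random walk, arXiv:2301.06318.

\bibitem{FMa} A. Faggionato and F. Martinelli, Hydrodynamic limit of a disordered lattice gas, \emph{Probab. Theory Related Fields} \textbf{127} (2003), 535--608.

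\bibitem{FM} A. Faggionato and P. Mathieu, Mott law as upper bound for a random walk in a random environment, \emph{Comm. Math. Phys.} \textbf{281} (2008), 263--286.

\bibitem{FSS} A. Faggionato, H. Schulz-Baldes and D. Spehner, Mott law as lower bound for a random walk in a random environment, \emph{Comm. Math. Phys.} \textbf{263} (2006), 21--64.

\bibitem{GK} A. Y. Gordon and A. S. Kechris, Measurable enumeration of eigenelements, \emph{Appl. Anal.} \textbf{71} (1999), 41--61.

\bibitem{GV} G. M. Graf and A. Vaghi, A remark on the estimate of a determinant by Minami, \emph{Lett. Math. Phys.} \textbf{79} (2007), 17--22.

\bibitem{Gr} G. Grimmett, \emph{Percolation}, 2nd ed., Springer, 1999.

\bibitem{HM} P. D. Hislop and P. M\"uller, A lower bound for the density of states of the lattice Anderson model, \emph{Proc. Amer. Math. Soc.} \textbf{136} (2008), 2887--2893.

\bibitem{JP} V. Jak\v si\'c and C.-A. Pillet, On a model for quantum friction II, \emph{Comm. Math. Phys.} \textbf{176} (1996), 619--644.

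\bibitem{KLM} A. Klein, O. Lenoble and P. M\"uller, On Mott's formula for the ac-conductivity in the Anderson model, \emph{Ann. of Math.} \textbf{166} (2007), 549--577.

\bibitem{Kl} F. Klopp, Decorrelation estimates for the eigenlevels of the discrete Anderson model in the localized regime, \emph{Comm. Math. Phys.} \textbf{303} (2011), 233--260.

\bibitem{Li} T. M. Liggett, \emph{Interacting Particle Systems}, Springer, 1985.

\bibitem{LSS} T. M. Liggett, R. H. Schonmann and A. M. Stacey, Domination by product measures, \emph{Ann. Probab.} \textbf{25} (1997), 71--95.

\bibitem{MA} A. Miller and E. Abrahams, Impurity conduction at low concentrations, \emph{Phys. Rev.} \textbf{120} (1960), 745--755.

\bibitem{Mi} N. Minami, Local fluctuation of the spectrum of a multidimensional Anderson tight binding model, \emph{Comm. Math. Phys.} \textbf{177} (1996), 709--725.

\bibitem{Mott} N. F. Mott, Conduction in non-crystalline materials III, \emph{Philos. Mag.} \textbf{19} (1969), 835--852.

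\bibitem{NR} F. Nathan and M. S. Rudner, Universal Lindblad equation for open quantum systems, \emph{Phys. Rev. B} \textbf{102} (2020), 115109.

\bibitem{Q} J. Quastel, Bulk diffusion in a system with site disorder, \emph{Ann. Probab.} \textbf{34} (2006), 1990--2036.

\bibitem{SA} M. Scandi and \'A. M. Alhambra, Thermalization in open many-body systems and KMS detailed balance, arXiv:2505.20064.

\bibitem{SNMU} K. Shiraishi, M. Nakagawa, T. Mori and M. Ueda, Quantum master equation for many-body systems: derivation based on the Lieb--Robinson bound, arXiv:2404.14067.

\bibitem{Si} B. Simon, Cyclic vectors in the Anderson model, \emph{Rev. Math. Phys.} \textbf{6} (1994), 1183--1185.

\bibitem{SW} B. Simon and T. Wolff, Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians, \emph{Comm. Pure Appl. Math.} \textbf{39} (1986), 75--90.

\end{thebibliography}

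\end{document}
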